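\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\gr}{\overline\nabla}
\newcommand{\lap}{\overline\Delta}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Fefferman--Stein decomposition]
{The Fefferman--Stein decomposition of BMO with sharp dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $b\in BMO(\R^n)$ admits the Fefferman--Stein decomposition
$$
b=g_0+\sum_{j=1}^nR_jg_j,\qquad \Big\|\Big(\sum_{j=0}^ng_j^2\Big)^{1/2}\Big\|_\infty\le A_n\|b\|_*.
$$
We prove that, for the usual norm defined by balls, the best $A_n$ is of exact order $(\log n)^{3/4}$. This is also the best constant in Fefferman's $H^1$--$BMO$ inequality. The same method shows that the best constant in the Stein--Weiss maximal inequality for $H^1$ is of exact order $\log n$.
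\end{abstract}

\maketitle

\section{Introduction}
Let $b$ be a real, locally integrable function on $\R^n$. For a Euclidean ball $B$ write $b_B=\frac1{|B|}\int_Bb$. The space $BMO(\R^n)$ is defined by the condition
$$\|b\|_*=\sup_B\frac1{|B|}\int_B|b-b_B|<\infty.$$

By the John--Nirenberg inequality \cite{JN}, such functions are exponentially integrable. For $n=1$ the sharp constants in this inequality are due to A. Korenovskii \cite{Ko} and A. Lerner \cite{Ler}. In higher dimensions the main issue is the dependence of the constants on $n$; see \cite{W,CSS,SZ}.

We study this issue for the theorem of C. Fefferman and E. Stein \cite{FS}, which explains the exponential integrability and describes $BMO$ completely. It says that, modulo constants,
\begin{equation}\label{dec}
b=g_0+\sum_{j=1}^nR_jg_j,\qquad \Big\|\Big(\sum_{j=0}^ng_j^2\Big)^{1/2}\Big\|_\infty\le A_n\|b\|_*,
\end{equation}
where $R=(R_1,\dots,R_n)$ are the Riesz transforms. Let $A_n$ denote the least admissible constant. Put
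$$\|f\|_{H^1}=\int_{\R^n}(f^2+|Rf|^2)^{1/2}.$$
Let $\mathcal S_0$ be the dense subspace of $H^1$ formed by the Schwartz functions whose spectrum is compact and omits the origin. By the Hahn--Banach theorem, $A_n$ is also the best constant in the duality inequality
\begin{equation}\label{dual}
\Big|\int_{\R^n}fb\Big|\le A_n\|f\|_{H^1}\|b\|_*\qquad(f\in\mathcal S_0).
\end{equation}

For $1<p<\infty$, the $L^p$ analogue of (\ref{dec}) holds with a constant independent of $n$, by a theorem of Stein \cite{St}. The classical proof of (\ref{dual}) rests on the subharmonicity of $|F|^{(n-1)/n}$ for harmonic gradients $F$, found by Stein and G. Weiss \cite{SW}, and it loses a power of $n$. We know of no earlier subpolynomial bound for $A_n$, and of no proof that $A_n$ is unbounded. Our main result determines its order.

\begin{theorem}\label{mr}
There are absolute constants $c,C>0$ such that for all $n\ge1$,
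$$c\big(\log(n+1)\big)^{3/4}\le A_n\le C\big(\log(n+1)\big)^{3/4}.$$
\end{theorem}

Let $P_y$ be the Poisson semigroup, and let $B_n$ be the best constant in the maximal inequality of \cite{SW},
$$\int_{\R^n}\sup_{y>0}\big(|P_yf|^2+|P_yRf|^2\big)^{1/2}dx\le B_n\|f\|_{H^1}.$$
The subharmonicity argument gives $B_n=O(n)$.

\begin{theorem}\label{max}
There are absolute constants $c,C>0$ such that for all $n\ge1$,
$$c\log(n+1)\le B_n\le C\log(n+1).$$
\end{theorem}

For cubes the growth in (\ref{dec}) is again polylogarithmic, although we do not determine the exponent.

\begin{corollary}\label{cubes}
If $\|b\|_*$ is defined by cubes with sides parallel to the axes, then the best constant in (\ref{dec}) lies between $c(\log(n+1))^{3/4}$ and $C(\log(n+1))^{5/4}$.
\end{corollary}

The main tool is a decomposition of harmonic gradients (Theorem \ref{main} below). At each scale we remove the gradient generated by a function of bounded variation, chosen by a minimization similar to that in \cite{CE}. What remains obeys the classical quadratic estimates with a loss of only $\log\log n$. The removed pieces are handled by Lemma \ref{one}, and this is where the exponent $3/4$ appears.

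The principle that the direction of a harmonic gradient controls its length underlies the work of S. Janson \cite{J} and A. Uchiyama \cite{U}. We also use Uchiyama's method of bounded potentials for Carleson embeddings (see \cite{PTW}). The proof of Lemma \ref{one} draws on time reversal of diffusions \cite{Fo,LZ} and on M. Ledoux's passage from $L^2$ to $L^1$ estimates \cite{Led}. The use of the heat semigroup to track dimensional constants in $BMO$ follows L. Slavin and P. Zatitskii \cite{SZ}, who obtained a version of Lemma \ref{heat} with a factor $\sqrt n$.

\section{Proof of Theorem \ref{mr}}
All constants implied by $\lesssim$ and $O(\cdot)$ are absolute, and $L=\log(n+20)$. Vectors carry the Euclidean norm and matrices the Hilbert--Schmidt norm. The operators $\nabla,\dv,\Delta$ act in $x\in\R^n$, while $\gr=(\partial_y,\nabla)$ and $\lap=\partial_y^2+\Delta$. Vectors in $\R^{1+n}$ are written as $e=(e_0,e')$. The letter $G$ denotes a standard Gaussian vector.

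Set $H_t=e^{t\Delta}$ and $\Lambda=(-\Delta)^{1/2}$, so that
$$P_y=e^{-y\Lambda}=\int_0^\infty H_t\,\pi_y(t)\,dt,\qquad \pi_y(t)=\frac{y}{\sqrt{4\pi}}\,t^{-3/2}e^{-y^2/4t}.$$
We have $y|\partial_y\pi_y|\lesssim\pi_{y/2}$. This and the formula for the Poisson kernel $P_y(x)$ give
\begin{equation}\label{ker}
\partial_y\frac{P_y(x)}y\le0,\quad y|\gr P_y(x)|\le nP_y(x),\quad y|\partial_yP_y(x)|\lesssim P_{y/2}(x).
\end{equation}
In particular, $y\Lambda P_y$ has norm $O(1)$ on $L^1$ and on $L^\infty$. For bounded, possibly vector-valued $g$, Bessel's inequality and subordination give
\begin{equation}\label{bes}
2t|\nabla H_tg|^2\le H_t|g|^2-|H_tg|^2,\qquad y|\gr P_yg|\lesssim\|g\|_\infty.
\end{equation}

Put $\D u=(-\Lambda u,\nabla u)$. Then $\D P_yu=\gr P_yu$ and $\|\Lambda u\|_{H^1}=\|\D u\|_1$. For $w\in BV(\R^n)$, with $\|\nabla w\|_1$ denoting the total variation, let
$$N_r(w)=r^{-1}\|w\|_1+\|\nabla w\|_1.$$
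Thus $\|\D P_sw\|_1\lesssim N_r(w)$ for $s\ge r/2$. Finally, for bounded $b$ put
$$b_t=H_tb,\qquad q_t=H_t(b^2)-b_t^2,\qquad \|b\|_H=\sup_{x,t}H_t\big(|b-b_t(x)|\big)(x).$$

\begin{lemma}\label{heat}
If $b$ is bounded, then $q_t^{1/2}\lesssim\|b\|_H\lesssim\|b\|_*$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a Brownian motion. The continuous martingale $M_s=b_{t-s}(x+\sqrt2\mathcal B_s)$ satisfies $\E(|M_t-M_s|\,|\,\mathcal F_s)\le\|b\|_H$. So the first estimate is the John--Nirenberg inequality for continuous martingales \cite[Ch.~2]{Ka}.

Let $\|b\|_*=1$. The volumes $v_n$ of the unit balls satisfy $v_{n-1}\le\sqrt n\,v_n$. Hence two balls of radius $\rho$ whose centers are within $\rho/(2\sqrt n)$ share at least half of their measure. By chaining,
\begin{equation}\label{chain}
|b_{B(x,\rho)}-b_{B(x',\rho)}|\lesssim1+\sqrt n\,|x-x'|/\rho.
\end{equation}
We can write $G=\rho\xi$, where $\xi$ is uniform in the unit ball and $\rho$ is an independent $\chi_{n+2}$ variable. Here $\operatorname{Var}\rho\le1$ and $\E\rho^{-2}=1/n$. Take two independent copies, and let $\beta(\rho_1,\rho_2)$ be the mean of $b(\rho_1\xi_1+\rho_2\xi_2)$ over $\xi_1,\xi_2$. Averaging in one variable at a time gives
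$$\E|b(\rho_1\xi_1+\rho_2\xi_2)-\beta(\rho_1,\rho_2)|\le2.$$
By (\ref{chain}), $|\beta(\rho_1,\rho_2)-\beta(\rho_1',\rho_2)|\lesssim1+\sqrt n|\rho_1-\rho_1'|/\rho_2$, and similarly in the second variable. Therefore $\E|\beta-\E\beta|\lesssim1$. This is the required bound at $(x,t)=(0,1)$. The general case follows by translation and dilation.
\end{proof}

Call $b$ \emph{normalized} if it is bounded and $q_t\le1$ for all $t$. In this case
\begin{equation}\label{bloch}
|\nabla b_t|\le t^{-1/2},\qquad |\partial_tb_t|\le\sqrt n/t,\qquad y|\nabla P_yb|+y^2|\nabla\Lambda P_yb|\lesssim1.
\end{equation}
Indeed, the first bound follows from (\ref{bes}), and the last from the first by subordination. The second follows from $2t\partial_tb_t(x)=\E\, b(x+\sqrt{2t}G)(|G|^2-n)$.

\begin{lemma}\label{one}
If $b$ is normalized, $r>0$ and $w\in BV(\R^n)$, then
$$\int|w|\,|\Lambda P_rb|\lesssim L^{3/4}N_r(w).$$
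\end{lemma}

\begin{proof}
By dilation, assume $r=1$. Set $\Phi=|\Lambda P_1b|$. We first show that
\begin{equation}\label{l2}
\int h^2\Phi\lesssim\|h\|_2^2+L^{3/4}\|h\|_2\|\nabla h\|_2\qquad(h\in W^{1,2}).
\end{equation}

Let $\|h\|_2=1$ and $I_0=4\|\nabla h\|_2^2$. Let $X_s=X_0+\sqrt2\mathcal B_s$, where $X_0$ has density $h^2$ and is independent of $\mathcal B$. For $s>0$ put
$$p_s=H_s(h^2),\qquad Z_s=(\nabla\log p_s)(X_s),\qquad I(s)=\E|Z_s|^2.$$
By the Cauchy--Schwarz inequality, $I(s)\le I_0$. For $s<S$ we have $\E(\psi(X_s)|X_S=z)=H_{S-s}(p_s\psi)(z)/p_S(z)$. In particular $\E(Z_s|X_S)=Z_S$, and so
\begin{equation}\label{orth}
\E|Z_s-Z_S|^2=I(s)-I(S).
\end{equation}

We need two comparisons. Let $0\le T<S$ and $\tau>0$. If the vector $a$ is a function of $X_T$, then $q_{\tau+S-T}\le1$ yields
\begin{equation}\label{forw}
\E|b_\tau(X_S+a)-b_{\tau+S-T}(X_T+a)|\le1.
\end{equation}
If $a$ is a function of $X_S$, then
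\begin{multline}\label{back}
\E\big|b_\tau(X_T+a)-b_{\tau+S-T}\big(X_S+2(S-T)Z_S+a\big)\big|\\
\le1+2\int_T^S\frac{\E|Z_s-Z_S|}{\sqrt{s-T}}\,ds.
\end{multline}
To prove (\ref{back}), condition on $X_S=z$. Then $a$, $Z_S$ and the number $c=b_{\tau+S-T}(z+2(S-T)Z_S+a)$ become constants. Set
$$\psi_s(x)=\big(H_{\tau+s-T}|b-c|\big)\big(x+2(s-T)Z_S+a\big).$$
Since $|b-c|$ is normalized, $|\nabla\psi_s|\le(s-T)^{-1/2}$. Also $\psi_S(z)\le1$ and $\psi_T\ge|b_\tau(\cdot+a)-c|$. From $(\partial_s-\Delta)(p_s\psi_s)=2(p_sZ_S-\nabla p_s)\cdot\nabla\psi_s$ we get
$$\frac d{ds}\E\big(\psi_s(X_s)\,|\,X_S=z\big)=2\E\big((Z_S-Z_s)\cdot\nabla\psi_s(X_s)\,|\,X_S=z\big).$$
Integrating in $s$ and averaging in $z$ gives (\ref{back}).

Now let $t\le\tau\le2t$ and $T\ge t$. Put $d=t-\tau/2$ and $S=T+d\le2T$. Consider the six random variables
$$
\begin{array}{lll}
b_\tau(X_0),& b_{\tau+T}(X_T+2TZ_T),& b_{\tau+T}(X_T+2TZ_S),\\[2pt]
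b_{\tau+S}(X_S+2SZ_S),& b_{\tau+S}(X_S+2TZ_T),& b_{2t+T}(X_T+2TZ_T).
\end{array}
$$
Estimate the five consecutive differences in $L^1$ by (\ref{back}), (\ref{bloch}), (\ref{back}), (\ref{bloch}) and (\ref{forw}), respectively. By (\ref{orth}), the second, third and fourth are each
$$\lesssim1+\sqrt T\,\big(I(T)-I(2T)\big)^{1/2}+t\sqrt{I_0/T}.$$
The last variable does not depend on $\tau$. Since $I$ is non-increasing, it follows that $\delta(t)=\sup_{t\le\tau\le2t}\E|b_\tau(X_0)-b_t(X_0)|$ satisfies
\begin{equation}\label{delta}
\delta(t)\lesssim1+t\sqrt{I_0/T}+\sqrt T\int_0^1\big(I(\sigma T)-I(2T)\big)^{1/2}\frac{d\sigma}{\sqrt\sigma}.
\end{equation}

Since $\Lambda P_1b=-\int_0^\infty(b_t-b_1)\,\partial_y\pi_y(t)|_{y=1}\,dt$, telescoping gives
$$\int h^2\Phi\lesssim\sum_{j\in\mathbb Z}2^{-|j|/2}\delta(2^j).$$
The terms with $j<0$ contribute $O(1+\sqrt{I_0})$, by (\ref{delta}) with $T=t$. Those with $2^j>n$ contribute $O(1)$, because $\delta\le\sqrt n$ by (\ref{bloch}). For the remaining $O(L)$ terms take $T=M2^j$ with $M\ge1$. We have
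$$\sum_j\big(I(\sigma M2^j)-I(M2^{j+1})\big)\le I_0\big(2+\log_2(1/\sigma)\big).$$
So, by the Cauchy--Schwarz inequality, these terms contribute
$$\lesssim1+\sqrt{I_0}\,\big(L/\sqrt M+\sqrt{ML}\,\big).$$
The choice $M=\sqrt L$ proves (\ref{l2}).

Next, suppose that $0\le w\in W^{1,1}$ vanishes outside $\{\Phi\ge\lambda\}$ and that $\|w\|_1=1$. For $h=H_s\sqrt w$,
$$\|h-\sqrt w\|_2^2\le\E\|w(\cdot+\sqrt{2s}G)-w\|_1\le\sqrt{2s}\,\|\nabla w\|_1.$$
Choose $s$ so that the right-hand side equals $1/4$. Then $\int_{\{w>0\}}h^2\ge1/4$, $\|h\|_2\le1$ and $\|\nabla h\|_2\le s^{-1/2}\lesssim\|\nabla w\|_1$. By (\ref{l2}), $\lambda\lesssim1+L^{3/4}\|\nabla w\|_1$. Hence there is an absolute $\lambda_0$ such that, for any value of $\|w\|_1$,
\begin{equation}\label{cheeger}
\lambda\|w\|_1\lesssim L^{3/4}\|\nabla w\|_1\qquad\text{if }\lambda\ge\lambda_0.
\end{equation}

Take a partition of unity $\{\eta_j\}_{j\ge0}$ on $[0,\infty)$ with $|\eta_j'|\lesssim2^{-j}$, where $\eta_0$ is supported in $[0,2\lambda_0]$ and $\eta_j$, $j\ge1$, in $[2^{j-1}\lambda_0,2^{j+1}\lambda_0]$. For any $w\in W^{1,1}$, apply (\ref{cheeger}) to $|w|\eta_j(\Phi)$, $j\ge1$, and sum. Since $|\nabla\Phi|\lesssim1$, we get $\int|w|\Phi\lesssim L^{3/4}N_1(w)$. Mollification extends this to $BV$.
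\end{proof}

Let $F=\gr P_yu$, where $u,\D u\in L^1$ and $u\ne0$. Write $F=We$ with $W=|F|$. By analyticity, the zeros of $W$ form a null set on each slice $\{y=\mathrm{const}\}$. Away from them, $\lap F=0$ gives $\lap W=W|\gr e|^2$. Since $F$ has zero curl and zero divergence,
$$\gr W=(e\cdot\gr W)e+W(e\cdot\gr)e,\qquad e\cdot\gr W=-W(\partial_ye_0+\dv e').$$
Thus, with $\kappa=\dv e'$,
\begin{equation}\label{struct}
\gr W=-W\kappa e+O(W|\gr e|).
\end{equation}
Pointwise we have only $|\kappa|\le\sqrt n|\gr e|$. The next lemma removes the factor $\sqrt n$ wherever $e'$ is close to a field with controlled divergence.

\begin{lemma}\label{slice}
Fix $y>0$. Let $\omega:\R^n\to\R^n$ be smooth, and let $0\le\f\le1$ be locally Lipschitz on $\{W>0\}$. If $|e'-\omega|\le1/2$ on $\{\f>0\}$, then
$$\int\f^2\frac{|\gr F|^2}W\,dx\lesssim\int WE^2\,dx,\qquad E=\f\big(|\gr e|+|\nabla\omega|+|\dv\omega|\big)+|\nabla\f|.$$
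\end{lemma}

\begin{proof}
Multiply $\f$ by $\min(1,(2+N^{-1}\log W)_+)$, where $N\ge\sqrt n$. By (\ref{struct}), this increases $E$ by at most an absolute factor. Since $W\to0$ at infinity and we may let $N\to\infty$, we can assume that $\f$ has compact support in $\{W>0\}$.

Let $Y=W\f^2(e'-\omega)$. Two integrations by parts give
$$\int\kappa\dv Y=\int\sum_{i,j=1}^n\partial_ie_j\,\partial_jY_i.$$
By (\ref{struct}),
$$\dv Y=W\f^2\kappa\big(1-e'\cdot(e'-\omega)\big)+O(W\f E),\qquad|\nabla Y|\lesssim W\f(\f|\kappa|+E).$$
The factor $1-e'\cdot(e'-\omega)$ is at least $1/2$ where $\f>0$. Hence $\int W\f^2\kappa^2\lesssim\int W(\f|\kappa|E+E^2)$, and so $\int W\f^2\kappa^2\lesssim\int WE^2$. It remains to use $|\gr F|^2=|\gr W|^2+W^2|\gr e|^2$ and (\ref{struct}).
\end{proof}

The same cut-off shows that the zeros of $W$ can be ignored when we differentiate $\f^2W$ below.

\begin{theorem}\label{main}
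Let $u\in\mathcal S_0$ with $\|\D u\|_1=1$, and let $r_0>0$. Put $r_k=4^kr_0$ and $S_k=\R^n\times[4r_k,16r_k]$. There are $w_k\in BV$ $(k\ge1)$, $y_k\in[2r_k,3r_k]$ and $\nu_k\in L^1$ $(k\ge0)$ such that the functions
$$F_k(y)=\D\Big(P_yu-\sum_{i=1}^kP_{y-r_i/2}w_i\Big),\qquad U_k(y)=P_{y-y_k}\nu_k$$
have the following properties.
\begin{enumerate}
\item[(a)] $\sum_kN_{r_k}(w_k)\le8$.
\item[(b)] $0\le\nu_k\le|F_k(y_k)|$ and $\sum_k\big\||F_k(y_k)|-\nu_k\big\|_1\lesssim\log L$.
\item[(c)] $|\partial_yF_k|\le\alpha_k\sqrt{U_k}+\beta_k$ on $S_k$, where $\alpha_k,\beta_k\ge0$ and
$$\sum_k\iint_{S_k}(y\alpha_k^2+\beta_k)\lesssim\log L.$$
\item[(d)] Let $q$ be smooth in the upper half-space, with bounded derivatives on each $S_k$. If $0\le q\le1$, $\lap q\le0$ and $y|\partial_yq|\lesssim1$, then
$$\sum_k\iint_{S_k}yU_k|\lap q|\lesssim\log L.$$
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the choice of $w_k$.} Suppose that $F_{k-1}$ has been defined. Consider on $L^1(\R^n;\R^{1+n})$ the seminorm
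$$p(V)=\inf_{w\in BV}\Big(\|V-\D P_{r_k/2}w\|_1+\tfrac18N_{r_k}(w)\Big).$$
The infimum is attained. Indeed, a minimizing sequence has a subsequence converging in $L^1_{\rm loc}$. Along it $\D P_{r_k/2}w$ converges pointwise, and Fatou's lemma and lower semicontinuity of the variation apply.

Let $w_k$ be a minimizer for $V=F_{k-1}(r_k)$, and set $m_k=\|F_k(r_k)\|_1$. Then $m_0\le1$ and
\begin{equation}\label{drop}
m_k+\tfrac18N_{r_k}(w_k)=p(V)\le\|F_{k-1}(r_k)\|_1\le m_{k-1}.
\end{equation}
This proves (a), and it also gives
\begin{equation}\label{diff}
\|F_k(y)-F_{k+j}(y)\|_1\lesssim m_k-m_{k+j}\qquad(y\ge r_{k+j}).
\end{equation}

By the Hahn--Banach theorem there is a field $g_k$ with $\langle g_k,\cdot\rangle\le p$ and $\langle g_k,V\rangle=p(V)$. Thus $|g_k|\le1$ and $|\langle g_k,\D P_{r_k/2}w\rangle|\le N_{r_k}(w)/8$ for all $w$. In particular,
\begin{equation}\label{norming}
\langle g_k,F_k(r_k)\rangle\ge m_k.
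\end{equation}
By the Hahn--Banach theorem again, for test functions $w$,
$$\langle g_k,\D P_{r_k/2}w\rangle=\langle h_k,w\rangle+\langle Y_k,\nabla w\rangle,$$
where $|h_k|\le1/(8r_k)$ and $|Y_k|\le1/8$. Since $|\Lambda P_{r_k/2}g_k|\lesssim1/r_k$, we conclude that
\begin{equation}\label{div}
|\dv(P_{r_k/2}g_k'-Y_k)|\lesssim1/r_k.
\end{equation}

\emph{Step 2: two comparison fields.} Let $j_1,j_2$ be the least integers with $4^{j_1}\ge16n^2L$ and $4^{j_2}\ge16L$. Set
$$\e_k=(m_k-m_{k+j_2})+L^{-1}(m_k-m_{k+j_1}).$$
Since $j_1\lesssim L$ and $j_2\lesssim\log L$,
\begin{equation}\label{sum}
\sum_k\e_k\lesssim\log L.
\end{equation}

Fix $k$. If $m_k=0$, take $\nu_k=\alpha_k=\beta_k=0$. Otherwise write $r=r_k$ and $F_k=We$. The function $M(y)=\int W\,dx$ is convex and non-increasing, and by (\ref{drop}) it lies between $m_{k+1}$ and $m_k$ on $[r,4r]$. Since $W$ is subharmonic, $\lap W\ge W|\gr e|^2$ in the sense of distributions. Testing this against a bump function in $y$, we get
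\begin{equation}\label{diss}
r\int_{2r}^{3r}\!\!\int W|\gr e|^2\,dx\,dy\lesssim m_k-m_{k+1}\le\e_k.
\end{equation}

For $2r\le y\le3r$ and $i=1,2$ put $l_i=k+j_i$ and $\Omega_i=P_{r_{l_i}-y}\,g_{l_i}$. Then $\int We\cdot\Omega_i=\langle F_k(r_{l_i}),g_{l_i}\rangle$. Hence, by (\ref{diff}) and (\ref{norming}),
\begin{equation}\label{close}
\int W\big(|e-\Omega_i|^2+1-|\Omega_i|^2\big)=2\int W(1-e\cdot\Omega_i)\lesssim m_k-m_{l_i}.
\end{equation}
Define
$$\omega_1=\Omega_1',\qquad\omega_2=P_{r_{l_2}/2-y}\big(P_{r_{l_2}/2}\,g_{l_2}'-Y_{l_2}\big).$$
Then $|\omega_2-\Omega_2'|\le1/8$. By (\ref{ker}), $s|\gr P_sg|\le n(1-|P_sg|^2)^{1/2}$ whenever $|g|\le1$. Using this for $\omega_1$, and (\ref{bes}) and (\ref{div}) for $\omega_2$, we obtain
\begin{equation}\label{omega}
r^2(|\gr\omega_1|+|\dv\omega_1|)^2\lesssim\frac{1-|\Omega_1|^2}L,\qquad r^2(|\gr\omega_2|+|\dv\omega_2|)^2\lesssim\frac1L.
\end{equation}

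Let $\eta_i=\min(1,(2-4|e'-\omega_i|)_+)$ and $\f=\eta_1+(1-\eta_1)\eta_2$. If $\eta_i<1$, then $|e-\Omega_i|>1/8$. Also, $\f<1$ implies $\eta_2<1$. So (\ref{close}) gives, on each slice,
\begin{equation}\label{bad}
\int_{\{\eta_1<1\}}W\lesssim L\e_k,\qquad\int_{\{\f<1\}}W\lesssim\e_k.
\end{equation}
Apply Lemma \ref{slice} to the pairs $(\eta_1,\omega_1)$ and $((1-\eta_1)\eta_2,\omega_2)$. Both resulting functions $E$, as well as $|\gr\f|$, are
$$\lesssim|\gr e|+|\gr\omega_1|+|\dv\omega_1|+\chi_{\{\eta_1<1\}}\big(|\gr\omega_2|+|\dv\omega_2|\big).$$
Therefore, by (\ref{diss})--(\ref{bad}),
\begin{equation}\label{good}
r\int_{2r}^{3r}\!\!\int a^2\,dx\,dy\lesssim\e_k,\qquad\text{where }a=\f\frac{|\gr F_k|}{\sqrt W}+2\sqrt W\,|\gr\f|.
\end{equation}

\emph{Step 3: proof of (b) and (c).} We claim that
\begin{equation}\label{rest}
\int_{2r}^{3r}\!\!\int(1-\f^2)|\partial_yF_k|\,dx\,dy\lesssim\e_k.
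\end{equation}
Let $s=y-r\in[r,2r]$. By (\ref{ker}), the kernel $P_s-s\partial_sP_s$ is non-negative, and it has mass one. Hence $\|F_k-s\partial_yF_k\|_1\le m_k$. Since $|F_k-s\partial_yF_k|\ge W-s\partial_yW$, it follows that
$$\int(1-\f^2)|F_k-s\partial_yF_k|\le m_k-\int\f^2W+s\int\f^2\partial_yW.$$
By (\ref{bad}), $\int\f^2W=m_k+O(\e_k)$ on every slice, and
$$\int(1-\f^2)|\partial_yF_k|\le O(\e_k/r)+\int\f^2\partial_yW.$$
Integrate in $y$, and integrate the last term by parts. The boundary terms differ by $O(\e_k)$. Since $\partial_y\f=0$ a.e. on $\{\f=1\}$, (\ref{bad}) and (\ref{good}) give $\iint W|\partial_y\f|\lesssim(r\e_k)^{1/2}(\e_k/r)^{1/2}$. This proves (\ref{rest}).

Choose $y_k\in[2r,3r]$ at which
$$r^2\|a\|_2^2+r\|z\|_1\lesssim\e_k,\qquad\text{where }z=(1-\f^2)|\partial_yF_k|,$$
and let $\nu_k=\f^2W$ at this height. Then (b) follows from (\ref{bad}) and (\ref{sum}).

For $\tau>0$ the function $P_\tau W(y_k)-W(y_k+\tau)$ is non-negative. Its integral is $M(y_k)-M(y_k+\tau)$, which is $\lesssim\tau\e_k/r$ by convexity. Apply $P_{y-y_k}$, divide by $\tau$ and let $\tau\to0$. Together with $\|W(y_k)-\nu_k\|_1\lesssim\e_k$, this shows that
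$$\zeta(y)=\partial_yU_k(y)-P_{y-y_k}\big(\partial_yW(y_k)\big)$$
has $L^1$ norm $O(\e_k/r)$ for $y\ge4r$. Set
$$\alpha_k=\big(P_{y-y_k}(a(y_k)^2)\big)^{1/2},\qquad\beta_k=P_{y-y_k}z(y_k)+|\zeta|.$$
Then $\iint_{S_k}(y\alpha_k^2+\beta_k)\lesssim\e_k$. At height $y_k$ we have $|\nabla\nu_k|\le a\sqrt{\nu_k}$ and $|\partial_yW|\le|\partial_yF_k|\le a\sqrt{\nu_k}+z$. By the Cauchy--Schwarz inequality, on $S_k$,
\begin{equation}\label{gradU}
|\nabla U_k|\le\alpha_k\sqrt{U_k},\qquad\max\big(|\partial_yU_k|,|\partial_yF_k|\big)\le\alpha_k\sqrt{U_k}+\beta_k.
\end{equation}
This contains (c).

\emph{Step 4: proof of (d).} The function $P_{y_{k+1}-y_k}|F_k(y_k)|$ majorizes $|F_k(y_{k+1})|$ and has integral at most $m_k$. On the other hand, $\|F_{k+1}(y_{k+1})\|_1\ge m_{k+2}$. Hence, by (\ref{diff}) and (\ref{bad}),
\begin{equation}\label{jump}
\|\nu_{k+1}-P_{y_{k+1}-y_k}\nu_k\|_1\lesssim\e_k+\e_{k+1}.
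\end{equation}

Let $\Psi=e^{-q}$, so that $|\lap q|+|\gr\Psi|^2\lesssim\lap\Psi$ and $y|\partial_y\Psi|\lesssim1$. Put $\Theta_k(y)=(y\frac d{dy}-1)\int U_k\Psi\,dx$. Since $U_k$ is harmonic,
$$\iint_{S_k}y\big(U_k\lap\Psi+2\gr U_k\cdot\gr\Psi\big)=\Theta_k(16r_k)-\Theta_k(4r_k).$$
We have $|\Theta_k|\lesssim1$ for $y\ge4r_k$. By (\ref{jump}), $|\Theta_k-\Theta_{k+1}|\lesssim\e_k+\e_{k+1}$ at $y=16r_k=4r_{k+1}$. Summing, and using (\ref{sum}) and (\ref{gradU}), we obtain
$$\sum_{k\le K}\iint_{S_k}yU_k\big(|\lap q|+|\gr\Psi|^2\big)\lesssim\log L+\sum_{k\le K}\iint_{S_k}y\alpha_k\sqrt{U_k}\,|\gr\Psi|.$$
Absorb the last term by the Cauchy--Schwarz inequality and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}]
We start with the lower bound. Since $A_n>0$, we may assume that $n$ is large. Let $J=\lfloor\log_{16}n\rfloor$. Write $x=(x^0,\dots,x^J)$ with $x^j\in\R^{d_j}$, where $d_j=4^j$ for $j\ge1$ and $d_0=n-\sum_{j\ge1}d_j\ge n/2$. Put
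$$a_0=d_0,\qquad a_j=\sqrt J\,d_j,\quad\sigma_j=\sqrt{Jd_j}\quad(1\le j\le J).$$
Note that $a_j\le a_0$. Fix a non-zero $\psi\in C_c^\infty(-1,0)$. Let $u=\prod_{j=0}^Ju_j(x^j)$, where $u_j$ is the probability density
\begin{equation}\label{shell}
u_j(x^j)=c_j\,\psi^2\big(d_j(|x^j|/a_j-1)\big).
\end{equation}
On its support, $|x^j|^{d_j-1}$ varies by a factor of at most $e$. So polar coordinates give
$$\int|\nabla u_j|^2/u_j+\|\Delta u_j\|_1\lesssim(d_j/a_j)^2.$$
Since $\sum_{j=0}^J(d_j/a_j)^2=2$, we get $\|\nabla u\|_1^2\le\int|\nabla u|^2/u\lesssim1$ and $\|\Delta u\|_1\lesssim1$. The formula
\begin{equation}\label{boch}
\Lambda u=\frac1{\sqrt{4\pi}}\int_0^\infty(u-H_tu)\,t^{-3/2}dt
\end{equation}
now shows that $f=\Lambda u$ satisfies $\|f\|_{H^1}\lesssim1$.

Let $b=\sum_{j=1}^Jb^j$, where
$$b^j(x)=\sigma_j^{-1}\big(a_j-\operatorname{dist}(x,E_j)\big)_+,\qquad E_j=\{|x^0|\le a_0,\ |x^j|\le a_j\}.$$
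On the support of $u$, the function $b^j$ takes its maximal value $\sqrt{d_j}$, and $|x^0|\ge a_0-1$. For such $x$, the event $\{x^0\cdot G^0\ge0,\ |G^0|^2\ge d_0/2\}$ has probability at least $1/4$. On this event, for $t\ge5a_j$,
$$|x^0+\sqrt{2t}\,G^0|^2\ge(a_0-1)^2+ta_0\ge(a_0+a_j)^2,$$
and so $b^j(x+\sqrt{2t}\,G)=0$. Thus $b^j-H_tb^j$ is non-negative on the support of $u$, and it is at least $\sqrt{d_j}/4$ there when $t\ge5a_j$. By (\ref{boch}),
$$\int fb\gtrsim\sum_{j=1}^J\sqrt{d_j/a_j}=J^{3/4}.$$

For bounded $b$, (\ref{dual}) extends to all $f\in H^1$. It therefore remains to check that $\|b\|_*\lesssim1$. Let $B$ be a ball of radius $\sigma\sqrt n$. The sum of the $b^j$ with $\sigma_j>\sigma/18$ has Lipschitz constant $O(1/\sigma)$. The uniform measure on $B$ is the projection of that on an $(n+1)$-dimensional sphere of the same radius. By the Poincar\'e inequality on this sphere, the sum has variance $O(1)$ on $B$.

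Now let $\sigma_j\le\sigma/18$. Since $v_{i-1}\le\sqrt i\,v_i$, the variable $x^j$ has density at most $\sigma^{-d_j}$ under the uniform measure on $B$. The function $b^j$ vanishes unless $|x^j|\le2a_j$, and this $d_j$-dimensional ball has volume at most $(9\sigma_j)^{d_j}$. Hence $(b^j)_B\le\sqrt{d_j}\,2^{-d_j}$, which is summable in $j$. Thus $\|b\|_*\lesssim1$ and $A_n\gtrsim J^{3/4}$.

We turn to the upper bound. By truncation and Lemma \ref{heat}, it suffices to show that
\begin{equation}\label{goal}
|\langle\Lambda u,b\rangle|\lesssim L^{3/4}
\end{equation}
for normalized $b$ and $u\in\mathcal S_0$ with $\|\D u\|_1=1$. Apply Theorem \ref{main} with an arbitrary $r_0$. Let
$$v=P_yb,\qquad q=\int_0^\infty q_t\,\pi_y(t)\,dt.$$
Then $0\le q\le1$ and $y|\partial_yq|\lesssim1$. Since $\partial_y^2\pi_y=\partial_t\pi_y$ and $(\partial_t-\Delta)q_t=2|\nabla b_t|^2$,
$$-\lap q=2\int_0^\infty|\nabla b_t|^2\pi_y(t)\,dt\ge2|\nabla v|^2.$$
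By (c), (d), the Cauchy--Schwarz inequality and the bound $y|\nabla v|\lesssim1$,
\begin{equation}\label{bulk}
\sum_k\iint_{S_k}y\,|\partial_yF_k|\,|\nabla v|\lesssim\log L.
\end{equation}

Let $-f_k$ be the zeroth component of $F_k$. Then $|\nabla f_k|\le|\partial_yF_k|$, because $F_k$ is a gradient. Set
$$p_k(y)=\int f_kv\,dx=\langle u,\Lambda P_{2y}b\rangle-\sum_{i=1}^k\langle w_i,\Lambda P_{2y-r_i/2}b\rangle$$
and $T_k=p_k-yp_k'$. Since $p_k''=4\int\nabla f_k\cdot\nabla v\,dx$,
$$|T_k(4r_k)-T_k(16r_k)|\le4\iint_{S_k}y\,|\partial_yF_k|\,|\nabla v|.$$
Further, at $y=4r_k=16r_{k-1}$ and with $s=2y-r_k/2$, Lemma \ref{one} and (\ref{bloch}) give
$$|T_k-T_{k-1}|\le|\langle w_k,\Lambda P_sb\rangle|+2y|\langle\nabla w_k,\nabla P_sb\rangle|\lesssim L^{3/4}N_{r_k}(w_k).$$
Finally, since $\sum_i\|w_i\|_1/r_i<\infty$,
$$|T_k(16r_k)|\lesssim\frac{\|b\|_\infty}{r_k}\Big(\|u\|_1+\sum_{i\le k}\|w_i\|_1\Big)\to0\qquad(k\to\infty).$$
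Telescoping, and using (a) and (\ref{bulk}), we get $|T_0(4r_0)|\lesssim L^{3/4}+\log L$. As $r_0\to0$, $T_0(4r_0)\to\langle\Lambda u,b\rangle$, and (\ref{goal}) follows.
\end{proof}

\section{Proof of Theorem \ref{max}}
For the lower bound let $n$ be large, and let $u$ be the density (\ref{shell}) on $\R^n$ with $d_j=a_j=n$. As above, $\|\D u\|_1\lesssim1$. Put $D(x)=(|x|^2-n^2)/n$, and let $2\le y\le\sqrt n$.

The function $P_yu$ is the density of $X+\sqrt{2T}\,G$, where $X,T,G$ are independent and $X,T$ have densities $u,\pi_y$. With probability at least an absolute $c_0>0$,
$$y^2\le T\le2y^2,\qquad n/2\le|G|^2\le2n,\qquad0\le X\cdot G\le n.$$
On this event $y^2/2\le D(X+\sqrt{2T}\,G)\le12y^2$.

Choose $0\le\eta\le1$ equal to $1$ on $\{y^2/2\le D\le12y^2\}$ and supported in $K_y=\{y^2/4\le D\le13y^2\}$, with $|\nabla\eta|\lesssim y^{-2}$. Since $|x|\le4n$ on $K_y$,
$$\int_{K_y}|\nabla P_yu|\ge\int P_yu\,\dv\Big(\eta\frac x{|x|}\Big)\ge c_0\frac{n-1}{4n}-O(y^{-2}).$$
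The shells $K_y$ with $y=8^j$ are disjoint. Summing over them gives $B_n\gtrsim\log n$.

For the upper bound, by density and monotone convergence, it suffices to estimate $\sup_{y\ge5r_0}|\D P_yu|$ in the setting of Theorem \ref{main}. Let $5r_k\le y\le20r_k$ and $4r_k\le s\le5r_k$. By (\ref{ker}) and the definition of $F_k$,
\begin{equation}\label{three}
|\D P_yu|\lesssim U_k(s)+P_{r_k}\big(|F_k(y_k)|-\nu_k\big)+\sum_i\sup_{\tau\ge r_i}|\D P_\tau w_i|.
\end{equation}
By (b), the sum over $k$ of the middle terms has $L^1$ norm $O(\log L)$. By (\ref{ker}),
$$\Big\|\sup_{\tau\ge r}|\D P_\tau w|\Big\|_1\lesssim\int_r^\infty\|\D P_{\tau/2}w\|_1\frac{d\tau}\tau\lesssim N_r(w)\int_r^\infty\min\Big(1,\frac{nr}\tau\Big)\frac{d\tau}\tau.$$
So, by (a), the last term in (\ref{three}) has $L^1$ norm $O(L)$.

To treat the first term, fix $0\le\xi\in C_c^\infty(4,5)$ with integral one, and average (\ref{three}) against $\xi(s/r_k)\,ds/r_k$. By duality, it is enough to show that
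\begin{equation}\label{lin}
\sum_k\iint_{S_k}U_k\,\mu\lesssim\log L,\qquad\mu(x,s)=\sum_k\theta_k(x)\frac{\xi(s/r_k)}{r_k},
\end{equation}
for every finite family of non-negative $\theta_k\in C_c^\infty$ with $\sum_k\theta_k\le1$. Consider the Green potential
$$q(\cdot,y)=\frac12\int_0^\infty\int_{|y-s|}^{y+s}P_\tau\mu(\cdot,s)\,d\tau\,\frac{ds}s,\qquad-\lap q=\mu/y.$$
We claim that $q+y|\partial_yq|\lesssim1$. The range $s\ge y/2$ contributes $O(1)$, since $\mu\lesssim1/s$. For $s<y/2$ and $|\tau-y|\le s$, (\ref{ker}) gives $P_\tau+y|\partial_\tau P_\tau|\lesssim P_{y/4}$ for the kernels. So this range contributes $\lesssim P_{y/4}\int_0^\infty\mu\,ds\le1$. Now (\ref{lin}) follows from (d), applied to a constant multiple of $q$. Hence $B_n\lesssim L$. \qed

\section{Proof of Corollary \ref{cubes}}
The example in Section 2 also works for cubes. Indeed, the uniform measure on a cube of side $\sigma$ obeys the same variance and density bounds as were used for a ball of radius $\sigma\sqrt n$.

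By (\ref{goal}) and the first estimate of Lemma \ref{heat}, it remains to prove that $\|b\|_H\lesssim\sqrt L$ if $b$ is bounded and has mean oscillation at most $1$ on every cube.

Let $a=C_1\sqrt L$ and $\ell=c_1/a$, with $C_1$ large and $c_1$ small. Let $k$ be the density of the sum of three independent uniform variables on $[-\ell/2,\ell/2]$, and let $K=k^{\otimes n}$. The mean oscillation of $b$ with respect to any translate of $K$ is at most $3$. Since $\int(k')^2/k\lesssim\ell^{-2}$, we have $\|K(\cdot+h)-K\|_1\lesssim|h|/\ell$. As in (\ref{chain}),
$$|b*K(x)-b*K(x')|\lesssim1+|x-x'|/\ell.$$
Hence $b*K$ is within $O(1)$ of a function with Lipschitz constant $O(1/\ell)$.

Let $\gamma$ be the standard Gaussian density on $\R$, and put
$$\nu_0(x)=\frac1{2\pi}\int_{-a}^a\frac{e^{i\xi x-\xi^2/2}}{\widehat k(\xi)}\,d\xi,\qquad\widehat k(\xi)=\Big(\frac{\sin(\ell\xi/2)}{\ell\xi/2}\Big)^3.$$
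Then $\nu_0*k=\gamma+O(e^{-a^2/2})$. For complex $|\xi|\le2a$ we have $|1/\widehat k-1|\le1/4$. For $|x|\le a/2$, shift the contour to $\operatorname{Im}\xi=x$. The vertical sides contribute $O(ae^{-a^2/2})$, and we obtain $\gamma(x)/2\le\nu_0(x)\le2\gamma(x)$.

Let $\nu$ be the restriction of $\nu_0$ to $[-a/2,a/2]$, normalized to have mass one. Then $\|\nu*k-\gamma\|_1\lesssim e^{-a^2/10}$. As a bounded perturbation of a Gaussian measure on an interval, $\nu$ satisfies the Poincar\'e inequality with an absolute constant. By tensorization, so does $\nu^{\otimes n}$. Consequently, $b$ has mean oscillation $O(1/\ell)$ with respect to $(\nu*k)^{\otimes n}$.

The total variation distance between this measure and $\gamma^{\otimes n}$ is $\delta\lesssim ne^{-a^2/10}$. Couple the two measures, and use the Cauchy--Schwarz inequality with $q_t\lesssim\|b\|_H^2$ on the exceptional event. For independent standard Gaussian vectors $G,G'$ we get
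$$\E|b(G)-b(G')|\lesssim1/\ell+\sqrt\delta\,\|b\|_H.$$
The same holds for all translates and dilates of $b$, so $\|b\|_H\lesssim1/\ell+\sqrt\delta\,\|b\|_H$. For $C_1$ large enough the last term is absorbed, and $\|b\|_H\lesssim\sqrt L$. \qed

\end{document}
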